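# Regular codimension one foliations on compact Kähler manifolds are transversely projective

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a regular codimension one holomorphic foliation on a compact Kähler manifold either has a transverse projective structure without poles, or has a transverse affine structure with simple poles along compact leaves. The same holds for singular foliations with reduced local holomorphic first integrals. If the fundamental group is finite, such a foliation is a fibration over $\mathbb P^1$. In particular, Touzet's conjecture on the algebraicity of regular foliations on rationally connected manifolds holds in codimension one.

## 1. Introduction

Throughout, $X$ is a connected compact Kähler manifold of dimension $n\ge2$, and $\mathcal F$ is a codimension one holomorphic foliation with normal bundle $N$.

### Previous results

Brunella [Br] classified regular foliations on compact surfaces. His list shows that each has a transverse projective structure, possibly with poles (see [FMP]). His proof relies on the classification of surfaces. In higher dimension, to my knowledge, such a structure was known only under additional hypotheses, notably when:

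- $X$ is a torus [Gh];
- $c_1(T_{\mathcal F})=0$ [T1];
- $N^*$ is pseudo-effective [T2];
- there is an invariant transverse measure without atoms [T3].

Touzet conjectured that regular foliations on rationally connected manifolds have algebraic leaves ([Dr, Conjecture 1.1]; see [FMST] for its status in 2026). Beyond surfaces, this was known for weak Fano manifolds [Dr], and in codimension one for threefolds with $-K_X$ nef [Fi]. The weak Fano result was recently extended to codimension one foliations with small singular set [Dr+, Theorem 1.4].

### New results

Say that $\mathcal F$ is *of Haefliger type* if $X$ is covered by open sets $U_i$ with holomorphic functions $z_i$ such that $dz_i$ defines $\mathcal F$ and vanishes only in codimension at least two. This includes regular foliations, foliations with Morse singularities, and, by Malgrange [Ma], foliations whose singular set has codimension at least three.

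A *compact leaf* is a compact connected reduced hypersurface which, near each of its points, has the form $\{z_i=\text{const}\}$.

**Theorem A.** *If $\mathcal F$ is of Haefliger type, at least one of the following holds.*

**(P)** *The $z_i$ can be chosen to differ by Möbius transformations. Thus $\mathcal F$ is defined by a holomorphic map $\widetilde X\to\mathbb P^1$ on the universal cover, equivariant for a representation $\pi_1(X)\to \mathrm{PSL}_2(\mathbb C)$, and submersive wherever $\mathcal F$ is regular.*

**(A)** *Outside a nonempty finite union of compact leaves, one can choose such local first integrals $\phi$ differing by affine transformations. The functions $\phi''/\phi'$, with derivatives taken in $z_i$, have simple poles along these leaves.*

Alternative (A) is needed already for turbulent foliations on surfaces [FMP]. When $X$ is projective, Theorem A makes the structure theorem for transversely projective foliations [LPT, Theorem D] applicable to every regular codimension one foliation.

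**Theorem B.** *If $\mathcal F$ is of Haefliger type and $\pi_1(X)$ is finite, then $\mathcal F$ is given by the fibres of a holomorphic map $X\to\mathbb P^1$.*

**Theorem C.** *A regular codimension one foliation on a rationally connected projective manifold is given by a smooth morphism to $\mathbb P^1$. Its fibres $Y$ satisfy $H^i(Y,\mathcal O_Y)=0$ for $i>0$. If $n=3$, they are rational surfaces.*

This proves the algebraicity conjecture in codimension one, in every dimension, and removes the nefness hypothesis from the theorem of [Fi]. The formulation of the conjecture in [Fi] also asks that the fibres be rationally connected. I do not prove that additional assertion for $n\ge4$.

**Corollary D.** *A foliation on $\mathbb P^2$ whose singularities are all radial or Morse centres has a rational first integral.*

### Method

The starting point is the idea of [T2]. Touzet combines the Hodge index theorem, the Zariski decomposition of $N^*$, and a curvature equation for a twisted $1$-form to obtain a transverse geometry. We use these tools when $N$ has positive degree, where no invariant metric need exist. We decompose $N$ instead of $N^*$. We apply the curvature equation to an auxiliary form $\theta$, which measures the failure of a meromorphic projective connection to be constant along the leaves. This form corresponds to the term $\omega_3$ of a Godbillon–Vey sequence [CLLPT].

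## 2. Three cocycles

Let $\mathcal F$ be of Haefliger type. Call a meromorphic function $f$ *basic* if $df\wedge dz_i=0$. The Milnor fibres of $z_i$ are connected [KM], so a basic germ is a meromorphic function of $z_i$ (compare [MM]). In particular, locally $z_i=h_{ij}(z_j)$ with $h_{ij}$ biholomorphic.

The functions $h_{ij}'(z_j)$ are the transition functions of $N$. We write line bundles additively. Let $\nu_i=h_{ij}'\nu_j$ be the frames of $-N$, and let $\omega:-N\to\Omega^1_X$ send $\nu_i$ to $dz_i$.

For a compact leaf $Y$, the bundles $\mathcal O(Y)|_Y$ and $N|_Y$ have the same locally constant transition functions. Hence
$$\mathcal O(Y)|_Y\cong N|_Y\ \text{ is flat.}\tag{1}$$

With $h=h_{ij}$ and $\mathrm{Sch}$ the Schwarzian derivative, the cocycles $(h''/h')\nu_j$ and $\mathrm{Sch}(h)\nu_j^2$ define classes
$$b\in H^1(X,-N),\qquad \sigma\in H^1(X,-2N).$$
The class $\omega(b)$ is represented by $d\log h_{ij}'$. Therefore $b\neq0$ whenever the real class $c_1(N)$ is nonzero. Since $d\log h'_{ij}\wedge d\log h'_{jk}=0$, we also get Bott's relation $c_1(N)^2=0$.

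An *affine connection* and a *projective connection* are collections of meromorphic functions satisfying, respectively,
$$a_j=h'a_i+h''/h',\qquad s_j=h'^2s_i+\mathrm{Sch}(h).$$
The polar set of a basic connection is a finite union of compact leaves. A basic holomorphic projective connection gives (P), by solving $\mathrm{Sch}(\phi_i)=s_i$. A basic affine connection with at most simple poles gives (A) or (P), by solving $\phi_i''/\phi_i'=a_i$. We shall construct one of these two objects.

An effective divisor $B$ *kills* $e\in H^1(X,-L)$ if $e$ maps to zero in $H^1(X,B-L)$.

If $B_1$ kills $\sigma$, there is a projective connection $s$ with poles bounded by $B_1$. Differentiating its transformation law gives
$$ds_j\otimes\nu_j^2-ds_i\otimes\nu_i^2=\omega(c_{ij}),\qquad c_{ij}=\bigl(2h'h''s_i+\mathrm{Sch}(h)'\bigr)\nu_j^3 .$$
Since $\omega$ is injective, this defines a third class $c\in H^1(X,B_1-3N)$. If $B_2$ kills $c$, write $c_{ij}=r_j\nu_j^3-r_i\nu_i^3$, with the poles of $r_i$ bounded by $B_1+B_2$. Then
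$$\theta=(ds_i-r_i\,dz_i)\otimes\nu_i^2\tag{2}$$
is a global meromorphic section of $\Omega^1_X(-2N)$. **If $\theta=0$, then $s$ is basic.**

These formulas still make sense after pulling back the $z_i$ by a generically finite surjection $X'\to X$. Averaging over the sheets turns a basic connection on $X'$ into a basic connection on $X$, and preserves holomorphy. In particular, we may replace $X$ by a finite étale cover when proving Theorem A.

## 3. The positive cone

Fix a Kähler form $\kappa$. For real $(1,1)$-classes put
$$\alpha\cdot\beta=\int_X\alpha\wedge\beta\wedge\kappa^{n-2},\qquad\deg\alpha=\alpha\cdot\kappa .$$
Let $\mathcal C=\{\alpha^2>0,\ \deg\alpha>0\}$. By the Hodge index theorem, $\overline{\mathcal C}$ is a convex cone, and:

- **(H1)** If $\alpha,\beta\in\overline{\mathcal C}$, then $\alpha\cdot\beta\ge\sqrt{\alpha^2\beta^2}$.
- **(H2)** If $0\ne\alpha\in\overline{\mathcal C}$ and $\alpha\cdot\beta=0$, then $\beta^2\le0$. Equality forces $\beta\in\mathbb R\alpha$, and forces $\beta=0$ if $\alpha\in\mathcal C$.

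Distinct prime divisors have nonnegative product, which vanishes exactly when they are disjoint.

A *metric map* is a nonconstant holomorphic map $\psi:\widetilde X\to\Sigma$, where $\Sigma$ is the round sphere or the Poincaré disc, equivariant for an isometric action of $\pi_1(X)$. The pull-backs of $T_\Sigma$ and of the area form descend to a line bundle $T_\psi$ and a semipositive form $\eta_\psi$ on $X$. The class of $\eta_\psi$ is a positive multiple of $c_1(T_\psi)$ for the sphere, and of $-c_1(T_\psi)$ for the disc.

The first lemma is the Bogomolov–Mumford–Reider argument (see [Re]).

**Lemma 1.** *Let $L$ be a line bundle with $0\neq c_1(L)\in\overline{\mathcal C}$. Let $0\to -L\to V\to\mathcal O\to0$ be the extension given by a nonzero $e\in H^1(X,-L)$.*

1. *If $V$ is stable, then $L^2=0$ and $L\cong T_\psi$ for a metric map $\psi$ to the sphere.*
2. *Otherwise $e$ is killed by an effective divisor $B\ne0$ such that*
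$$L-2B\in\overline{\mathcal C},\qquad (L-B)\cdot B_k\le0\ \text{ for each component }B_k\text{ of }B.\tag{3}$$
*If moreover $(L-B)\cdot B=0$, then $L-B$ is trivial on the subscheme $B$.*

*Proof.* We have $(4c_2(V)-c_1(V)^2)\kappa^{n-2}=-L^2\le0$. If $V$ is stable, it is Hermite–Einstein [UY]. Lübke's inequality and its equality case [Ko] give $L^2=0$ and show that $\mathbb P(V)$ is unitary flat. The section defined by $-L\subset V$ gives $\psi$.

Otherwise $V$ has a saturated invertible subsheaf of degree at least $-\frac12\deg L$. It cannot lie in $-L$, so it maps isomorphically to some $\mathcal O(-B)\subset\mathcal O$. Thus $B$ kills $e$, $B\neq0$, and $\deg(L-2B)\ge0$.

The resulting section of $V(B)$ has a zero scheme $Z$ which is empty or of pure codimension two, with $\deg Z=B\cdot(B-L)$. Hence $(L-2B)^2=L^2+4\deg Z\ge0$. On $B$, the section takes values in $(B-L)|_B$ and vanishes only on $Z$. This proves the remaining assertions. ∎

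The next lemma solves the trace of Touzet's equation $T=\eta_T$ and uses Demailly's identity [De]. On manifolds it is also a special case of [Si].

**Lemma 2.** *Suppose $0\neq c_1(L)\in\overline{\mathcal C}$ and $0\ne\theta\in H^0(X,\Omega^1_X(-L))$. Then $L^2=0$, and there is a metric map $\psi$ to the disc with $T_\psi\cong-L$ and $d\psi=\theta$. The conclusion $L^2=0$ also holds on compact Kähler orbifolds.*

*Proof.* For a smooth metric $e^{-\varphi}$ on $L$, put
$$T=i\partial\bar\partial\varphi,\qquad\eta=ie^\varphi\theta\wedge\bar\theta,\qquad D\theta=d\theta+\partial\varphi\wedge\theta .$$
Integrating the identity $i\partial\bar\partial\eta=T\wedge\eta+e^\varphi D\theta\wedge\overline{D\theta}$ gives
$$\int_X T\wedge\eta\wedge\kappa^{n-2}=-\|D\theta\|^2.\tag{4}$$

We choose the metric so that $T-\eta$ is primitive. Start with a metric for which $\Lambda T$ is a constant $\lambda>0$. Put $f=\Lambda\eta\geq0$ and $\square=\Lambda i\partial\bar\partial$. We must solve
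$$\square u+\lambda=fe^u.$$
A very negative constant is a subsolution. Let $\bar f>0$ be the mean of $f$, and solve $\square v=f-\bar f$. Then $Av+A'$ is a supersolution once $A\bar f\ge\lambda$ and $e^{Av+A'}\ge A$. So a smooth solution exists [KW].

Since $\eta\wedge\eta=0$, the Hodge–Riemann relations and (4) now give, with suitably normalised $L^2$ norms,
$$4\pi^2L^2=-2\|D\theta\|^2-\|T-\eta\|^2 .$$
Thus $L^2=0$, $D\theta=0$ and $T=\eta$. The argument so far is unchanged on an orbifold. The last two equations are the Maurer–Cartan equations of the hyperbolic plane, and they integrate on $\widetilde X$ to $\psi$. ∎

**Lemma 3.** *Let $\Delta$ be an effective real divisor with $L-\Delta\in\mathcal C$. Let $\theta$ be a meromorphic section of $\Omega^1_X(-L)$, locally of the form $ds-r\,dz$, where $z$ is holomorphic and $s,r$ have poles bounded by $\Delta$. Then $\theta=0$.*

*Proof.* Take a log resolution $\pi:X'\to X$ of $\Delta$. Let $E$ be the support of $\pi^*\Delta$, and put $\Delta'=(\lceil k\pi^*\Delta\rceil+E)/k$. Give $X'$ the orbifold structure with charts $x_j=y_j^k$ along the components $\{x_j=0\}$ of $E$.

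Differentiation raises the pole order in $y_j$ by at most one. So $\pi^*\theta$ is a holomorphic orbifold section of $\Omega^1(-L')$, where $L'=\pi^*L-\Delta'$. For $k$ large and a Kähler class close to $\pi^*\kappa$, both $L'^2$ and $\deg L'$ are positive. This class contains an orbifold Kähler form, so Lemma 2 gives $\theta=0$. ∎

## 4. Proof of Theorem A: the first two cases

Recall that $N^2=0$.

### The case $\deg N\le0$

This goes as in [T2]. If $\deg N<0$, apply Lemma 2 to $\omega$, with $L=-N$. The map $\psi$ gives (P). If $\deg N=0$, then $c_1(N)=0$ by (H2). With a flat metric, (4) shows that $\omega$ is closed in unitary flat frames. Its local primitives give (P).

From now on $\deg N>0$, so $0\ne c_1(N)\in\overline{\mathcal C}$.

### The case where $N\cdot D_0<0$ for some prime divisor $D_0$

No positive multiple of $N$ is represented by a semipositive form. Apply Lemma 1 to $\sigma$, with $L_1=2N$. The stable case is excluded, so $\sigma$ is killed by a divisor $B_1$ satisfying (3). If $\sigma=0$, take $B_1=0$.

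The class $c$ lies in $H^1(X,-L_2)$, where
$$L_2=3N-B_1=2N+(N-B_1)\in\overline{\mathcal C}\setminus\{0\}.$$
If $L_2^2=0$, then $L_2$ is a positive multiple of $N$, by (H1) and (H2). So the stable case is again excluded, and $c$ is killed by a divisor $B_2\geq0$ satisfying (3). We obtain $s$ and $\theta$ as in (2).

To bound their poles, we construct a Zariski decomposition of $N$. Let $\mathcal D$ be the finite set of components of $D_0+B_1+B_2$. The effective real divisors $\Delta$ supported on $\mathcal D$ with $N-\Delta\in\overline{\mathcal C}$ form a compact set. Choose one maximising $(N-\Delta)^2$, and put $P=N-\Delta$.

Comparison with $\varepsilon D_0$ shows that $P\in\mathcal C$. Varying each coefficient of $\Delta$ gives $P\cdot D\ge0$ for $D\in\mathcal D$, with equality for the components of $\Delta$. Consequently
$$P\cdot\Delta=0,\qquad\Delta^2=-P^2.\tag{5}$$

**Claim.** *Let $L=mP+\Gamma$ with $m>0$ and $0\le\Gamma\le m\Delta$. If $B\geq0$ is supported on $\mathcal D$ and satisfies (3), then $B\le\Gamma$.*

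Write $B-\Gamma=B'-\Gamma'$ with $B',\Gamma'$ effective and without common components. Suppose $B'\ne0$. From $(L-B)\cdot B'\le0$ we get $B'^2\ge mP\cdot B'\ge0$. Hence $P\cdot B'>0$ by (H2). By (H1),
$$(P\cdot B')^2\ge P^2B'^2\ge mP^2\,(P\cdot B'),$$
so $P\cdot B'\ge mP^2$. But $0\le P\cdot(L-2B)\le mP^2-2P\cdot B'$. This contradiction proves the claim.

Applied to $L_1$ and then to $L_2$, the claim gives $B_1\le2\Delta$ and $B_1+B_2\le3\Delta$. By (5), the class $2N-3\Delta=2P-\Delta$ has square $3P^2>0$ and positive product with $P$. It therefore lies in $\mathcal C$. Lemma 3 gives $\theta=0$, so $s$ is basic.

A compact leaf $Y$ in the polar set of $s$ would lie in the support of $\Delta$. Then $P\cdot Y=0$, so $Y^2<0$, contrary to (1). Hence $s$ is holomorphic and (P) holds.

## 5. Vertical divisors

In Sections 5–7 we assume that $\deg N>0$ and that $N\cdot D\ge0$ for every prime divisor $D$.

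Call a nonzero effective divisor *vertical* if its class lies in $\mathbb R_{>0}N$. By (H2), this means $N\cdot B=B^2=0$. Compact leaves are vertical by (1). Call $X$ *fibred* if it maps holomorphically onto a curve with connected vertical fibres.

Suppose that $c_1(L)\in\mathbb R_{>0}N$ in Lemma 1(2). Then $0\le N\cdot(L-2B)=-2N\cdot B\le0$, so $L-2B$ is proportional to $N$. Therefore
$$B\text{ is vertical},\qquad (L-B)|_B\text{ is trivial},\qquad\deg(L-B)\ge\deg B.\tag{6}$$

Every irreducible component of a vertical divisor is orthogonal to $N$, hence to all vertical divisors. It follows that the connected components of a vertical divisor are vertical.

**Lemma 4.** *Let $B$ be connected and vertical.*

1. *A divisor supported on $B$ and orthogonal to its components is a rational multiple of $B$. So is any connected vertical divisor meeting $B$.*
2. *Let $f\not\equiv0$ be a meromorphic section of a flat line bundle on a connected neighbourhood of $B$, with poles only on $B$. Near $B$, its divisor is a multiple of $B$.*
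3. *If $f$ is a nonconstant holomorphic function near $B$, its level sets close to $B$ are compact vertical divisors.*

*Proof.* (1) Given such a divisor $G$, take the largest $t$ with $G-tB\ge0$. If $G-tB\neq0$, it meets a component of $B$ outside its support, contradicting orthogonality. For the second assertion, each component of a vertical divisor is orthogonal to $B$, so it is either contained in $B$ or disjoint from $B$.

(2) Write $\operatorname{div}f=G+R$, with $G$ supported on $B$ and $R\ge0$ containing no component of $B$. Then $0=(G+R)\cdot B=R\cdot B$, so $R$ misses $B$. Now apply (1) to $G$.

(3) We may assume $f|_B=0$. By (2), $f$ has no other zeros near $B$. Its small level sets are therefore compact and homologous to a positive multiple of $B$. ∎

### The case with no vertical divisor

Since $b\ne0$, Lemma 1 and (6) give a metric map $\psi$ with $T_\psi\cong N$.

We claim that there is no metric map $\psi'$ with $T_{\psi'}\cong mN$ and $m\ne0,1$. Otherwise $\eta_\psi\wedge\eta_{\psi'}$ has mass zero, so $d\psi\wedge d\psi'=0$. The ratio $d\psi'/d\psi$ is then a meromorphic section of $(m-1)N$. Write its divisor as $G_+-G_-$, with $G_\pm$ effective and without common components.

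Along each component, $d\psi$ or $d\psi'$ vanishes. Hence $N\cdot G_\pm=0$, and so $G_\pm^2\le0$. The equality
$$0=G_+^2+G_-^2-2G_+\cdot G_-$$
forces $G_\pm^2=0$. One of $G_\pm$ is nonzero, hence vertical. This proves the claim.

By Lemma 1 and (6), it follows that $H^1(X,-2N)=H^1(X,-3N)=0$. So $s$ and $\theta$ in (2) can be taken holomorphic. Lemma 2 and the claim for $m=-2$ give $\theta=0$. Thus (P) holds.

## 6. Vertical divisors exist, but $X$ is not fibred

For a connected vertical $B$, let $K_B\subset\operatorname{Pic}(X)\otimes\mathbb Q$ consist of the elements with class in $\mathbb RN$ that have a nonzero multiple trivial on $B_{\rm red}$. The following arguments are due to Totaro [To] and Neeman [Ne]; see also [LPT, §2].

**Lemma 5.** *Suppose $X$ is not fibred, and let $B$ be connected and vertical.*

1. *We have $\dim K_B\le1$. If $B'$ is vertical and disjoint from $B$, then $K_B=\mathbb QB'$ and $\mathbb QB\cap\mathbb QB'=0$.*
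2. *There are no three pairwise disjoint vertical divisors. Holomorphic functions near $B$ are constant.*
3. *If a line bundle with class in $\mathbb R_{>0}N$ is trivial on a vertical divisor, that divisor is connected.*
4. *Let $G$ be vertical with the same support as $B$, and suppose $\mathcal O(G)$ is trivial on $B_{\rm red}$. Then no line bundle $Q$ with class in $\mathbb R_{>0}N$ is trivial on $G+B$.*

*Proof.* Let $\widehat B$ be the disjoint union of Kähler resolutions of the components of $B$. We first show that
$$H^1(X,\mathcal O)\longrightarrow H^1(\widehat B,\mathcal O)\quad\text{is injective.}\tag{7}$$
Otherwise the Albanese tori of these components generate a proper subtorus of $\operatorname{Alb}X$. The map from $X$ to the quotient torus is nonconstant and contracts $B$. The pull-back $\beta$ of a Kähler form has a nonzero class in $\overline{\mathcal C}$ orthogonal to $N$. By (H2) this class is proportional to $N$, so $\beta\wedge\beta=0$. The image is thus a curve, and Stein factorisation shows that $X$ is fibred.

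(1) By (7), the map $\operatorname{Pic}^0X\to\operatorname{Pic}^0\widehat B$ has finite kernel. So $c_1$ embeds $K_B$ in the rational points of a line. A relation $kB\sim lB'$ would give a base point free pencil with vertical fibres, which is excluded.

(2) If $B,B',B''$ are connected, vertical and disjoint, then $\mathbb QB'=K_B=\mathbb QB''$, contrary to (1). Now use Lemma 4(3).

(3) If $B',B''$ were two connected components, the bundle would lie in $K_{B'}\cap K_{B''}=\mathbb QB''\cap\mathbb QB'=0$.

(4) Suppose $Q$ is trivial on $W=G+B$. Both $Q$ and $G$ lie in $K_B$, so $\mathcal O(kG)|_W$ has a trivialisation for some $k>0$. After scaling, its restriction to $B_{\rm red}$ is the $k$-th power of a trivialisation $t_0$ of $\mathcal O(G)$. The local $k$-th roots extending $t_0$ are unique, so they glue to a trivialisation $t$ of $\mathcal O(G)|_W$.

Since $t|_G$ extends to $W$, its coboundary in $H^1(X,\mathcal O)$ comes from $H^1(X,-B)$. It therefore vanishes by (7). So $t|_G$ extends to a global section of $\mathcal O(G)$. Its divisor is disjoint from $G$, contrary to (1). ∎

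By Lemma 5(2), a finite étale cover of $X$ is not fibred either, since the images of its fibres would be vertical. So the hypotheses of this section pass to such covers, with the pulled-back Kähler form.

**Lemma 6.** *Let $\psi$ be a metric map with $[\eta_\psi]\in\mathbb R_{>0}N$. Then its target is the sphere, and a subgroup of index at most two in $\pi_1(X)$ fixes a point.*

*Proof.* Let $B$ be connected and vertical. Since $\eta_\psi\cdot B=0$, the map $\psi$ is constant on a connected component of the preimage of $B$. Normalise this constant to $0$. The stabiliser of the component acts by rotations, so near $B$ we may regard $\psi$ as a section of a unitary flat line bundle. By Lemma 4(2), its divisor there is a vertical divisor $G$.

Normalise $dd^c\log|w|^2=[0]$. Scale the area form to be $dd^cp$, where $p(w)=\log(1+|w|^2)$ or $p(w)=-\log(1-|w|^2)$. There are $\lambda>0$ and a function $u$ on $X$ with $dd^cu=\eta_\psi-\lambda[G]$. Near $B$, the function
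$$u-p(\psi)+\lambda\log|\psi|^2$$
is pluriharmonic. It is constant on $B$, and we normalise $u$ so that this constant is zero. Locally it is then the real part of a unique holomorphic function vanishing on $B$. These functions glue, so they vanish by Lemma 5(2).

By analytic continuation, $u=p(\psi)-\lambda\log|\psi|^2$ on a dense open subset of $\widetilde X$. Hence $p(w)-\lambda\log|w|^2$ is invariant under $\pi_1(X)$. Its singularities show that the orbit of $0$ lies in $\{0,\infty\}$. For the disc, $|\psi|$ would descend to $X$, and $\psi$ would be constant by the maximum principle. ∎

Consider a stable extension in Lemma 1 with $c_1(L)\in\mathbb R_{>0}N$. On the cover given by Lemma 6, it splits into line bundles of equal degree, and so is not stable. Pull-back by a finite étale cover is injective on cohomology. Therefore **every nonzero class in $H^1(X,-L)$ is killed, on a finite étale cover, by a divisor satisfying (6).**

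Apply this to $b$ and replace $X$ by the cover. We obtain a vertical divisor $D$ killing $b$ such that $P=N-D$ satisfies
$$P|_D\cong\mathcal O_D,\qquad\deg P\ge\deg D.\tag{8}$$

**Lemma 7.** *For $m\ge2$, the divisor $D$ kills every class in $H^1(X,-mP-D)$.*

*Proof.* Conditions (8) persist on finite étale covers, and the conclusion descends. So we may assume that the class is killed by a vertical divisor $B$ such that $Q=mP+D-B$ is trivial on $B$ and $\deg Q\ge\deg B$. Both $B$ and $D$ are connected by Lemma 5(3).

Suppose they are disjoint. Then $P\in\mathbb QB$ and $Q\in\mathbb QD$, so
$$mP-B=Q-D\in\mathbb QB\cap\mathbb QD=0.$$
This gives $\deg D=\deg Q\ge\deg B=m\deg P\ge m\deg D$, which is impossible.

Hence $B$ and $D$ are proportional. If $B\not\le D$, then $G=B-D$ is vertical, $\mathcal O(G)=mP-Q$ is trivial on $D$, and $Q$ is trivial on $G+D$. This contradicts Lemma 5(4). So $B\le D$. ∎

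Apply Lemma 7 to the image of $\sigma$ in $H^1(X,-2P-D)$. We obtain $s$ with poles bounded by $2D$. Then $c\in H^1(X,-3P-D)$ is killed by $D$, so $\theta$ has poles bounded by $3D$. By (8), the class of $2N-3D=2P-D$ lies in $\mathbb R_{>0}N$. Lemmas 2 and 6 force $\theta=0$. Thus $s$ is basic, and (P) holds if $s$ has no pole.

Otherwise $D$ contains a compact leaf $Y$, and $D=kY$ by Lemma 4(1). By (1) and (8), the bundle $\mathcal O((k-1)Y)$ is trivial on $Y$. If $k\ge2$, this contradicts Lemma 5(4) with $G=(k-1)Y$, $B=Y$ and $Q=P$. Hence $D=Y$.

Since $Y$ kills $b$, there is an affine connection $a$ with simple poles on $Y$. Normalise $z_i=0$ on $Y$. The functions $(z_ia_i)|_Y$ glue, so they equal a constant $\rho$. Thus $a_i\,dz_i-\rho\,dz_i/z_i$ is holomorphic.

The forms $d(a_i\,dz_i)$ therefore glue to a holomorphic $2$-form on $X$. Since $a_j\,dz_j-a_i\,dz_i=d\log h'_{ij}$, its de Rham class is a linear combination of $c_1(N)$ and $[Y]$. This class has type $(1,1)$, so the form is zero. Hence $a$ is basic, and Theorem A holds.

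## 7. The fibred case

Let $g:X\to S$ have connected vertical fibres $Y_t$, where $t$ is a local coordinate on the curve $S$.

If $\omega\wedge dg=0$, pull back a nonzero meromorphic $1$-form from $S$ and write it as $u_i(z_i)\,dz_i$. Then $u_i'/u_i$ is a basic affine connection with at most simple poles. So assume $\omega\wedge dg\ne0$. We shall construct a Lie algebra of basic transverse vector fields of dimension at most three.

We use the following fact: a holomorphic $1$-form $u$ on $g^{-1}(U)$ with $u\wedge dg=0$ comes from $U$. Indeed $u=f(t)\,dt$ with $f$ meromorphic, and $f$ has no pole because $g^*(dt/t)$ is not holomorphic.

### Step 1. A vanishing statement

If $c_1(L)\in\mathbb R_{>0}N$, give $L$ a metric whose curvature is the pull-back of an area form on $S$. Let $v$ be a harmonic $(0,1)$-form with values in $-L$. The Bochner–Kodaira–Nakano identity gives $D'v=0$ and $v\wedge\overline{dg}=0$. Conjugation thus gives an antilinear injection
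$$H^1(X,-L)\hookrightarrow\{u\in H^0(X,\Omega^1_X(L)):u\wedge dg=0\}.\tag{9}$$

Since $b\neq0$, we get a nonzero meromorphic section $u/dg$ of $N+g^*K_S$, with poles only in fibres. Its divisor is orthogonal to every component of every fibre. It is therefore supported in fibres, and is a rational combination of fibres by Lemma 4(1).

Make a finite base change clearing the denominators, and resolve singularities. We keep the notation $X,g,z_i$ for the result, and write $N$ for the pulled-back bundle. Now
$$N=g^*A,\qquad\deg A>0.$$
The $dz_i$ may now vanish on divisors, which does not affect the argument below.

For $k\ge1$, (9) gives $h^1(X,-kN)\le h^0(S,K_S+kA)=h^1(S,-kA)$. By the Leray sequence,
$$H^0\bigl(S,R^1g_*(-kN)\bigr)=0.\tag{10}$$

### Step 2. A formal transverse coordinate

Glue the sheaves $\mathcal O_{U_i}[[\tau_i]]$ by the Taylor series
$$\tau_i=h_{ij}(z_j+\tau_j)-h_{ij}(z_j).$$
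The resulting sheaf of algebras has a flat connection $\nabla$, the derivation extending $d$ with $\nabla\tau_i=-dz_i$. The ideal $\mathfrak m=(\tau_i)$ satisfies $\mathfrak m^k/\mathfrak m^{k+1}=-kN$.

We claim that $\mathfrak m$ has a generator $y$ on $g^{-1}(U)$ for each disc $U\subset S$. It has one modulo $\mathfrak m^2$. Suppose it has one modulo $\mathfrak m^k$ over every disc, where $k\geq2$. Then $y,\dots,y^{k-1}$ is a local basis of $g_*(\mathfrak m/\mathfrak m^k)$. Each $y^l$ with $l\ge2$ lifts canonically modulo $\mathfrak m^{k+1}$. So the coboundary
$$g_*(\mathfrak m/\mathfrak m^k)\longrightarrow R^1g_*(-kN)$$
factors through $g_*(\mathfrak m/\mathfrak m^2)=-A$. It is thus a global section of $R^1g_*((1-k)N)$, and vanishes by (10). As $U$ is Stein, $y$ lifts. This proves the claim.

Let $\mathcal W$ be the sheaf of Lie algebras locally equal to $\mathcal O_X[[\tau_i]]\partial_{\tau_i}$, and let $\mathcal V=g_*\mathcal W$. Then $\mathcal V|_U=\mathcal O_U[[y]]\partial_y$. Its filtration $\mathcal V^k=y^k\mathcal V$ has graded pieces $(1-k)A$, for $k\ge0$.

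Write $\nabla y=\sum_k\omega_ky^k$ and $\Theta=\sum_k\omega_k\,y^k\partial_y$. If $d$ denotes differentiation of the coefficients of a series in $y$, the induced connection on $\mathcal W$ satisfies
$$\nabla v=dv+[\Theta,v],\qquad d\Theta+\tfrac12[\Theta,\Theta]=0.\tag{11}$$

The sheaf $\mathcal K=g_*\Omega^1_X/\Omega^1_S$ is torsion-free by the fact above, hence locally free. Changing $y$ changes $\Theta$ by an element of $dt\otimes\mathcal V$. So $\Theta$ defines a global map
$$\Phi:\mathcal K^*\to\mathcal V .$$
It is nonzero, because $\omega_0$ is a unit times $dz_i$ and $\omega\wedge dg\neq0$.

### Step 3. The Lie algebra generated by the image of $\Phi$

For a local section $\alpha$ of $g_*\Omega^1_X$, put
$$\|\alpha\|^2(t)=\int_{Y_t}i\alpha\wedge\bar\alpha\wedge\kappa^{n-2}.$$
This is locally bounded on $S$, and defines a metric on $\mathcal K$ outside a finite set. There,
$$i\partial\bar\partial\|\alpha\|^2=g_*(d\alpha\wedge\overline{d\alpha}\wedge\kappa^{n-2})\ge0 .$$
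Applying this to all multiples $e^{f(t)}\alpha$ with $f$ holomorphic shows that $\log\|\alpha\|$ is subharmonic. So the metric is seminegatively curved.

Consequently every coherent subsheaf of $\bigoplus_{l=1}^m\mathcal K^{\otimes l}$ has degree at most zero. Indeed, the logarithm of the norm of a local generator of its determinant is subharmonic outside a finite set and bounded above, so it is subharmonic everywhere.

Let $\mathfrak g_m$ be the image of the map $\bigoplus_{l=1}^m(\mathcal K^*)^{\otimes l}\to\mathcal V$ given by iterated brackets of $\Phi$. The kernels of the maps to $\mathcal V/\mathcal V^k$ are decreasing subbundles, so they stabilise. Thus $\mathfrak g_m$ is a vector bundle which embeds in some $\mathcal V/\mathcal V^k$. By the preceding paragraph, $\deg\mathfrak g_m\ge0$. If $\mathfrak g_m$ has rank $r$, the filtration gives
$$0\le\deg\mathfrak g_m\le\sum_{k=0}^{r-1}(1-k)\deg A=\frac{r(3-r)}2\deg A .$$
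Hence $r\le3$.

Choose $m$ with $r$ maximal, and let $\mathfrak g$ be the saturation of $\mathfrak g_m$ in $\mathcal V$. It contains every $\mathfrak g_l$, so it is a Lie subalgebra. It lies between $\mathfrak g_m$ and the saturation of $\mathfrak g_m$ in $\mathcal V/\mathcal V^k$. So it is a vector bundle, of rank $1\le r\le3$.

### Step 4. Flatness and conclusion

Choose a local basis $dt,\alpha_1,\alpha_2,\dots$ of $g_*\Omega_X^1$, and write
$$\Theta=dt\otimes w+\sum_l\alpha_l\otimes v_l .$$
The $v_l$ span the image of $\Phi$. Put $\delta=\partial_t+\operatorname{ad}w$. Modulo $\mathfrak g$, the flatness equation in (11) reads
$$\sum_l(dt\wedge\alpha_l)\otimes\delta v_l=0 .$$
The $dt\wedge\alpha_l$ are independent over $\mathcal O_U$, and $\mathcal V/\mathfrak g$ is torsion-free. Hence $\delta v_l\in\mathfrak g$. Since $\delta$ is a derivation, it preserves $\mathfrak g$. Therefore $\nabla$ preserves $g^*\mathfrak g\subset\mathcal W$.

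The flat sections of $g^*\mathfrak g$ form a local system of $r$-dimensional Lie algebras on $X$. A flat section $\sum_k f_k\tau_i^k\partial_{\tau_i}$ satisfies $df_k=(k+1)f_{k+1}\,dz_i$. It is therefore the Taylor series of a basic vector field $f_0\,\partial_{z_i}$, all of whose $z_i$-derivatives are holomorphic.

*Suppose $r=3$.* The Wronskian is the determinant of $g^*\mathfrak g\to\mathcal W/\mathfrak m^3\mathcal W$. It is not identically zero, and both bundles have degree zero, so it vanishes nowhere. Hence the vector fields solve a unique equation
$$f'''+p_2f''+p_1f'+p_0f=0$$
with holomorphic basic coefficients. By Lie's classification, near a general point the algebra is $\langle1,\phi,\phi^2\rangle\partial_\phi$, for a coordinate $\phi(z_i)$ unique up to Möbius transformations. Then $p_1=2\,\mathrm{Sch}(\phi)$. So $p_1/2$ is a basic holomorphic projective connection. Averaging gives (P) on the original manifold.

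*Suppose $r\le2$.* There is a local subsystem of rank one: for $r=2$ take the derived algebra, since independent vector fields in one variable do not commute. If $f\,\partial_{z_i}$ generates it, then $a_i=-f'/f$ is a basic affine connection, with $a_i\,dz_i=-d\log f$. Average it down to the original manifold. Outside codimension two the covering is finite, and the averaged form is locally a constant times $d\log\operatorname{Norm}(f)$. So the averaged connection has at most simple poles.

This completes the proof of Theorem A. ∎

## 8. Applications

### Proof of Theorem B

It suffices to treat simply connected $X$, since the deck group acts on the base of a fibration with connected fibres defining the foliation. In case (P), the developing map is the required map to $\mathbb P^1$.

Otherwise (A) holds, and by Section 4 so do the standing assumptions of Section 5. Let $Y_1,\dots,Y_l$ be the polar leaves of the affine connection $a$. Let $-\lambda_k$ be the residue of $a\,dz$ on $Y_k$. The form $\xi=\exp(\int a\,dz)\,dz$ is locally defined up to a constant factor, and defines $\mathcal F$.

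Numerically trivial line bundles on $X$ are trivial. So for $k\ge2$ there is a meromorphic function $f_k$ with divisor $m_kY_k-n_kY_1$, where $m_k,n_k>0$. Consider a closed meromorphic $1$-form with poles on $\bigcup Y_k$ and constant residue along each $Y_k$. By the residue theorem and simple connectedness, it has the form
$$df_0+\sum_{k\ge2}\mu_k\,df_k/f_k,\tag{12}$$
where $f_0$ has poles only on $\bigcup Y_k$.

If all the $\lambda_k$ are integers, then $\xi$ extends to a global form of this type.

Otherwise, say $\lambda_1\notin\mathbb Z$. Near a point of $Y_1$ there is a transverse coordinate $w(z)$, unique up to a constant factor, with $\xi$ proportional to $d(w^{1-\lambda_1})$. So $\zeta=dw/w$ is defined on a neighbourhood of $Y_1$, and defines $\mathcal F$ there. For some $m>0$, choose a meromorphic section $\varsigma$ of $-mN$ whose divisor is a multiple of $Y_1$. The global form $d\log(\xi^m/\varsigma)$ is of type (12). Near $Y_1$,
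$$m(1-\lambda_1)\,\zeta=d\log(\xi^m/\varsigma)-d\log(\zeta^m/\varsigma).$$

In both cases, $\mathcal F$ is defined near $Y_1$ by a combination of differentials and logarithmic differentials of single-valued meromorphic functions $u_j$, with poles only on $Y_1$. Some $u_j$ is nonconstant. By Lemma 4(2), it or its inverse is holomorphic near $Y_1$. By Lemma 4(3), its nearby level sets are compact and vertical. Every $u_j$ is constant on their components, so these components are invariant by $\mathcal F$.

By Lemma 5(2), $X$ is fibred. The level sets lie in fibres and fill an open set, so $\mathcal F$ is this fibration. Its base is $\mathbb P^1$, because $X$ is simply connected. ∎

### Proof of Theorem C

A rationally connected manifold $X$ is simply connected and satisfies $H^i(X,\mathcal O)=0$ for $i>0$. Theorem B and Stein factorisation give $g:X\to\mathbb P^1$ with connected fibres. Since $\mathcal F$ is regular, every fibre is a multiple of a smooth leaf.

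Around a fibre of multiplicity $m$, the monodromy of $R^ig_*\mathbb Q$ has order dividing $m$. So the monodromy factors through the orbifold fundamental group of the base. This group is a quotient of $\pi_1(X)$, hence trivial (compare [FMP]).

By Deligne's invariant cycle theorem, $H^i(X,\mathbb Q)\to H^i(Y,\mathbb Q)$ is onto for a smooth fibre $Y$. Hence $H^i(Y,\mathcal O_Y)=0$ for $i>0$. For any fibre $mY_0$, flatness and Riemann–Roch give
$$1=\chi(\mathcal O_Y)=\chi(\mathcal O_{mY_0})=m\,\chi(\mathcal O_{Y_0}).$$
So $m=1$, and $g$ is smooth.

Now let $n=3$, and suppose the fibres are not rational. Since $h^1(Y,\mathcal O_Y)=0$, they have nonnegative Kodaira dimension. Run the minimal model program over $\mathbb P^1$. Each exceptional divisor dominates $\mathbb P^1$, so by Mori's classification each step blows down to a smooth curve in a smooth threefold. By the chain rule, the family remains smooth. We may therefore assume that its fibres are minimal surfaces.

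A smooth projective family over $\mathbb P^1$ whose fibres have semiample canonical bundle is birationally isotrivial [VZ, Theorem 0.1]. By uniqueness of minimal models and the Matsusaka–Mumford theorem, all our fibres are then isomorphic. So the family is locally trivial. The fibre $Y$ is not uniruled and has $h^1(\mathcal O_Y)=0$, so its automorphism group is discrete. Hence the family is $Y\times\mathbb P^1$, contradicting rational connectedness. ∎

### Proof of Corollary D

Blow up the radial points. The resulting surface is simply connected, and the transformed foliation has only Morse singularities. Apply Theorem B. ∎

## References

[Br] M. Brunella, *Feuilletages holomorphes sur les surfaces complexes compactes*, Ann. Sci. École Norm. Sup. 30 (1997).

[CLLPT] D. Cerveau, A. Lins Neto, F. Loray, J. V. Pereira, F. Touzet, *Complex codimension one singular foliations and Godbillon–Vey sequences*, Mosc. Math. J. 7 (2007).

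[De] J.-P. Demailly, *On the Frobenius integrability of certain holomorphic p-forms*, in Complex Geometry, Springer, 2002.

[Dr] S. Druel, *Regular foliations on weak Fano manifolds*, arXiv:1510.04732.

[Dr+] S. Druel et al., *Bondal's conjecture in dimension five*, arXiv:2606.03424.

[Fi] J. P. Figueredo, *Codimension one regular foliations on rationally connected threefolds*, arXiv:2110.09617.

[FMP] G. Fazoli, C. Melo, J. V. Pereira, *Transversely projective structures on smooth foliations on surfaces*, arXiv:2405.02273.

[FMST] T. Fassarella, W. Mendson, J. P. dos Santos, F. Touzet, *Foliations with small singular set in arbitrary characteristic*, arXiv:2607.18571.

[Gh] É. Ghys, *Feuilletages holomorphes de codimension un sur les espaces homogènes complexes*, Ann. Fac. Sci. Toulouse 5 (1996).

[KM] M. Kato, Y. Matsumoto, *On the connectivity of the Milnor fiber of a holomorphic function at a critical point*, in Manifolds–Tokyo 1973.

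[Ko] S. Kobayashi, *Differential Geometry of Complex Vector Bundles*, Princeton, 1987.

[KW] J. Kazdan, F. Warner, *Curvature functions for compact 2-manifolds*, Ann. of Math. 99 (1974).

[LPT] F. Loray, J. V. Pereira, F. Touzet, *Representations of quasiprojective groups, flat connections and transversely projective foliations*, arXiv:1402.1382.

[Ma] B. Malgrange, *Frobenius avec singularités, I*, Publ. Math. IHÉS 46 (1976).

[MM] J.-F. Mattei, R. Moussu, *Holonomie et intégrales premières*, Ann. Sci. École Norm. Sup. 13 (1980).

[Ne] A. Neeman, *Ueda theory: theorems and problems*, Mem. Amer. Math. Soc. 415 (1989).

[Re] I. Reider, *Vector bundles of rank 2 and linear systems on algebraic surfaces*, Ann. of Math. 127 (1988).

[Si] C. Simpson, *Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization*, J. Amer. Math. Soc. 1 (1988).

[To] B. Totaro, *The topology of smooth divisors and the arithmetic of abelian varieties*, Michigan Math. J. 48 (2000).

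[T1] F. Touzet, *Feuilletages holomorphes de codimension un dont la classe canonique est triviale*, Ann. Sci. École Norm. Sup. 41 (2008).

[T2] F. Touzet, *Uniformisation de l'espace des feuilles de certains feuilletages de codimension un*, arXiv, March 2011; Bull. Braz. Math. Soc. 44 (2013).

[T3] F. Touzet, *Feuilletages holomorphes admettant une mesure transverse invariante*, arXiv:1409.3445.

[UY] K. Uhlenbeck, S.-T. Yau, *On the existence of Hermitian–Yang–Mills connections in stable vector bundles*, Comm. Pure Appl. Math. 39 (1986).

[VZ] E. Viehweg, K. Zuo, *On the isotriviality of families of projective manifolds over curves*, J. Algebraic Geom. 10 (2001).
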